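\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\cores}{cores}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fp}{\mathbb{F}_p}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ra}{\rightarrow}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
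\newtheorem*{intro}{Theorem}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\title{Sublinear bounds for the Mordell--Weil ranks of \'etale covers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ellenberg bounded the Mordell--Weil ranks in a pro-$p$ tower of Jacobians by a constant times the dimension, and asked whether every curve has an \'etale cover whose rank is less than its genus. We show that the linear bound becomes sublinear for suitable twists of suitable covers. In particular, over any number field, a curve of genus $g\geq 2$ has \'etale covers of arbitrarily large genus $G$ and of rank $O(G^{1-1/(2g+1)}(\log G)^2)$.
\end{abstract}

\section{Introduction}

Throughout, $F$ is a number field with absolute Galois group $G_F$. Curves are smooth and geometrically connected, and covers are finite \'etale maps of such curves. We write $J(Y)$ and $g(Y)$ for the Jacobian and the genus of the compactification of $Y$. A {\em form} of a cover $Y\ra X$ is a cover of $X$ over $F$ which becomes isomorphic to it over $\bar F$.

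A {\em pro-$p$ tower} is a sequence of covers $\cdots\ra X_2\ra X_1\ra X_0=X$ in which each $X_n\ra X$ is geometrically Galois of $p$-power degree. Suppose that the tower has good reduction away from a finite set $T$ of places containing those above $p\infty$, and that $G_F$ acts trivially on $H_1(X_{\bar F},\Fp)$. Ellenberg \cite[Theorem 3.1]{El} proved that
\begin{equation}
\rank J(X_n)(F)\leq 2\dim_{\Fp}H^1(G_T(F),\Fp)\cdot g(X_n),
\label{eq:ell}
\end{equation}
and likewise for subquotients of $J(X_n)$. Here $G_T(F)$ is the largest quotient of $G_F$ unramified outside $T$. For the Fermat tower over $\Q$ with $p$ odd, he lowered the constant to $1+o(1)$.

We show that, if one is allowed to choose the covers and their forms, the constant can be made to tend to $0$. Our main theorem requires no hypothesis on the field or on the Galois action.

\begin{intro}[Theorem \ref{th:main}]
Let $X/F$ be a proper curve of genus $g\geq2$. There are a constant $C$ and covers $Y\ra X$ over $F$, of arbitrarily large genus, with
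\[
\rank J(Y)(F)\leq C\,g(Y)^{1-\frac1{2g+1}}(\log g(Y))^2 .
\]
\end{intro}

The degrees of these covers involve two primes. Within a pro-$p$ tower we obtain the following.

\begin{intro}[Theorem \ref{th:prop}]
Let $X/F$ be a proper curve of genus at least $2$, and let $p$ be a prime. After a finite extension of $F$, there are a pro-$p$ tower $(Y_n)$ over $X$ satisfying the hypotheses of \eqref{eq:ell}, a constant $C$, and for each $n$ a form $Y_n'$ of $Y_n\ra X$, such that
\[
\rank J(Y'_n)(F)\leq Cp^{-n}g(Y_n').
\]
\end{intro}

For $X=\P^1-\{0,1,\infty\}$ the same conclusion holds over every number field containing $\mu_p$; see Example~\ref{ex:fermat}.

\subsection{Motivation and history}

Chabauty's method applies to a curve whose rank is less than its genus. With this in mind, Question A of \cite{El} asks whether every $X/F$ has a cover $Y/F$ with $\rank J(Y)(F)<g(Y)$. The constants obtained there are too large to decide this. Theorem~\ref{th:main} answers the question affirmatively for all proper curves of genus at least $2$ over all number fields. The restriction on the genus is necessary, since covers of a proper curve of genus at most $1$ have the same genus and rank as the curve.

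Later work has mostly concerned the analogous inequality in Kim's non-abelian method. Over $\Q$ it was proved for curves with CM Jacobian by Coates and Kim \cite{CK}, for curves dominating these by Ellenberg and Hast \cite{EH}, and recently for all pointed proper curves of genus at least $2$ by Zehavi \cite{Ze}. Those theorems bound Selmer varieties, and do not produce covers of small rank.

Our method comes instead from the study of Selmer groups in twist families. Lowering a Selmer rank by twisting at well-chosen primes is a technique of Mazur and Rubin \cite{MR}. The moment computation in Section~\ref{s:moment} follows the pattern introduced by Heath-Brown \cite{HB} and developed by Fouvry and Kl\"uners \cite{FK}, Smith \cite{Sm}, and Koymans and Smith \cite{KS}. We also take from \cite{Sm} the description of Selmer groups by symbols, and the idea of removing large Tamagawa ratios by an isogeny. Smith shows that the average rank of the quadratic twists of an abelian variety is bounded, by a constant depending on the variety. We need two further things. The bound must be explicit and independent of the base field, and it must hold simultaneously for all the Prym varieties of a torsor under a non-constant Galois module. Theorem~\ref{th:twist} provides this.

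We should be clear about what is not proved. Our twists ramify at many primes of good reduction, so the covers we construct have no $F$-points, and the forms $Y'_n$ are not claimed to fit into a single tower. Thus we do not obtain a sublinear bound for every tower with $T$ fixed. Nor do we bound the ranks of the twists to which the points of $X(F)$ lift, as an application to rational points would require.

\section{Twists of Prym varieties}

For a finite $G_F$-module $D$, write $D^\vee$ for its group of characters. If $pD=0$, we identify $D^\vee$ with $\Hom(D,\Fp)$ and put $D^*=\Hom(D,\mu_p)$. The twist of a $D$-torsor $Y$ by $\xi\in H^1(F,D)$ is denoted $Y^\xi$. This section and the next prove the following theorem.

\begin{thm}
Let $Z/F$ be a proper curve of genus at least $2$. Let $W$ be a finite $\Fp[G_F]$-module and $A$ a finite $G_F$-module of order prime to $p$, possibly trivial. Let $Y\ra Z$ and $U\ra Z$ be geometrically connected torsors under $W$ and $A$. Assume that
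\begin{itemize}
\item[(a)] no element of $G_F$ multiplies a nonzero $\chi\in W^\vee$ by a scalar other than $1$;
\item[(b)] each element of $A$ acts on the Tate module $V_pJ(Y\times_ZU)$ as some element of $G_F$ does.
\end{itemize}
Let $b$ be the number of $G_F$-orbits on $(W^\vee-\{0\})\times A^\vee$. Then there is a $\xi\in H^1(F,W)$ with
\[
\rank J(Y^\xi\times_ZU)(F)\leq\rank J(U)(F)+32\,g(Z)^2\,b .
\]
\label{th:twist}
\end{thm}

Condition (a) holds if $p=2$, or if $G_F$ acts unipotently on $W$. Put $h=2g(Z)-2$, so that $\dim W\leq h+2$.

Choose a nonzero $\chi\in W^\vee$ for each $G_F$-orbit of lines. Let $E=E_\chi$ be its field of definition, which by (a) is also the field of definition of its line. Let $P_\chi/E$ be the Prym variety of the $\Fp$-torsor $(Y/\ker\chi)\times_ZU\ra U$. It has an action of $\Z[\zeta]$, where $\zeta$ is a primitive $p$th root of unity; put $\lambda=\zeta-1$. An abelian variety $P/E$ with such an action has a twist $P^\eps$ by $\zeta^\eps$ for each $\eps\in\Hom(G_E,\Fp)$, and $P^\eps[\lambda]=P[\lambda]$. Decomposing the Jacobian under $W$ gives
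\begin{equation}
\rank J(Y^\xi\times_ZU)(F)=\rank J(U)(F)+\sum_\chi\rank P_\chi^{\chi\circ\xi}(E_\chi).
\label{eq:decomp}
\end{equation}
If $b_\chi$ is the number of $G_E$-orbits on $A^\vee$, then $b=(p-1)\sum_\chi b_\chi$.

Let $G_A$ be the normal subgroup of $G_F$ consisting of the elements which act on $V_pJ(Y\times_ZU)$ as elements of $A$. By (b) it surjects onto $A$. It commutes with the faithful action of $W$ and preserves the Weil pairing, so it acts trivially on $W$ and on $\mu_p$.

Let $\mathcal I_\chi$ be the class of abelian varieties over $E$ with an action of $\Z[\zeta]$ which are $E$-isogenous to $P_\chi$. The first homology of $Z_{\bar F}$ with coefficients in a nontrivial character has dimension $h$. So for $P'\in\mathcal I_\chi$, the group $G_A$ acts on $V_pP'$ through $A$, with each character occurring $(p-1)h$ times. Since $P'[p]$ is filtered by $p-1$ copies of $P'[\lambda]$,
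\begin{equation}
\text{each character of $A$ has multiplicity $h$ in $P'[\lambda]\otimes\bar\F_p$.}
\label{eq:mult}
\end{equation}

By Faltings \cite{Fa}, an isogeny class over a number field contains finitely many isomorphism classes. Fix a finite Galois extension $K/F$ over which $\mu_p$, $W$, and $P'[p^2]$ are constant, for all $\chi$ and all $P'\in\mathcal I_\chi$. Put $\Delta=\Gal(K/F)$. We identify $\mu_p(K)$ with $\Fp$, and write $k_a$ for the resulting $\Fp$-valued Kummer character of an element $a$.

We shall twist at primes which split in $K$. These primes cannot detect classes inflated from $\Gal(K/E)$, so we first dispose of such classes by a preliminary twist.

\begin{lem}
There are a class $\xi_0\in H^1(F,W)$ and a finite set $S$ of places of $F$ with the following property. Let $\chi$ be as above, put $\eps_0=\chi\circ\xi_0$, let $P'\in\mathcal I_\chi$, and let $D\subset P'[\lambda]$ be a $G_E$-submodule. Then the classes in $H^1(\Gal(K/E),D)$ which vanish in $H^1(E_v,P'^{\eps_0})$ for all $v$ above $S$ form a space of dimension at most $h(2h+5)$.
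\label{le:inflated}
\end{lem}

\begin{proof}
For each pair $(\sigma,w)\in\Delta\times W$ such that $\sigma$ fixes $w$ and $\mu_p$, choose a prime $\pp$ of $K$, unramified over $F$, with Frobenius $\sigma$. Take these over distinct primes of $F$, prime to $p$ and of good reduction for $J(Y\times_ZU)$, and let $S$ be the set of these primes of $F$. In the fixed field $K^\sigma$ choose an element $a$ of valuation $1$ below $\pp$, and of valuation $0$ at the other primes above $S$. Then $\cores_{K^\sigma/F}(k_a\otimes w)$ maps inertia at $\pp$ onto $\Fp w$, and is unramified at the other primes of $S$. Let $\xi_0$ be the sum of these classes.

Put $G=\Gal(K/E)$ and $D'=P'[\lambda]$. Choose $w$ with $\chi(w)\neq0$, and let $G'\subset G$ be the subgroup fixing $w$ and $\mu_p$. Its index is at most $p^{h+3}$. We claim that a cocycle $x$ representing one of our classes satisfies
\begin{equation}
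x(\sigma)\in(\sigma-1)D'\qquad\text{for all }\sigma\in G'.
\label{eq:loctriv}
\end{equation}
Let $v$ be the place of $E$ below the prime chosen for $(\sigma,w)$. As $v\nmid p$, the group $H^1(E_v,P'^{\eps_0}[p^\infty])$ injects into $H^1(E_v,P'^{\eps_0})$. So $x$ is, at $v$, the coboundary of a point of $P'^{\eps_0}[p^\infty]$. Since $x$ is unramified, this point is fixed by inertia. Inertia acts through the full group $\langle\zeta\rangle$, so the point lies in $D'$. This proves \eqref{eq:loctriv}.

Write $D'=(D')^{G_A}\oplus D'_1$, and decompose $D$ and $x$ accordingly. Both components of $x$ satisfy \eqref{eq:loctriv}. The image of $G_A$ in $G$ lies in $G'$, so the restriction of $x$ to $G_A$ factors through $A$ and is a coboundary. By inflation-restriction, the second component of $x$ is a coboundary. In view of \eqref{eq:mult}, we may therefore assume that $\dim D'=h$.

Let $(D_i)$ be a composition series of $D$, and consider the cocycles $x:G\ra D_i$ satisfying \eqref{eq:loctriv}. Let $\bar x$ be the reduction of $x$ to $V=D_i/D_{i-1}$, and let $G_V$ be the kernel of the action on $V$. Choose a linear form $f$ on $D'$ which kills $D_{i-1}$ but not $D_i$. Then $f\circ x$ is a homomorphism on $G_V$. By \eqref{eq:loctriv} it vanishes on the stabilizer of $f$ in $G_V\cap G'$, which has index at most $p^{2h+3}$ in $G_V$. So these homomorphisms span a space of dimension at most $2h+3$.

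If $f\circ x$ vanishes on $G_V$, then the submodule $\bar x(G_V)$ of $V$ is zero, and $\bar x$ is a cocycle of $G/G_V$. Aschbacher and Guralnick \cite{AG} proved that $|H^1(\Gamma,V)|<|V|$ for a faithful irreducible $\Fp$-representation $V$ of a finite group $\Gamma$. So the cocycles of $G/G_V$ have dimension at most $2\dim V$. Summing over $i$ gives the bound $h(2h+3)+2h$.
\end{proof}

Enlarge $S$ so that it contains the places above $p\infty$, the primes of bad reduction of our curves and covers, and the primes at which $K/F$ or $\xi_0$ ramifies, and so that $\OO_{K,S}$ is a principal ideal domain. The conclusion of Lemma~\ref{le:inflated} persists.

\begin{lem}
For each $\chi$ there is a $P/E$, isogenous to $P_\chi$ compatibly with $\Z[\zeta]$, such that every $G_E$-submodule $N\subset P[\lambda]$ satisfies
\[
\prod_{v\mid S}\frac{|L_v(N)|}{|H^0(E_v,N)|}\leq1,\qquad\text{where }L_v(N)=\ker\bigl(H^1(E_v,N)\ra H^1(E_v,P^{\eps_0})\bigr).
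\]
\label{le:isogeny}
\end{lem}

\begin{proof}
For an abelian variety $B/E$ with good reduction outside $S$, put
\[
\Omega(B)=\prod_{v\mid S}\int_{B(E_v)}|\nu|_v\cdot\prod_{v\nmid S}|\nu/\nu_v|_v ,
\]
where $\nu$ is a nonzero invariant form of top degree and $\nu_v$ is a N\'eron form at $v$. By the product formula this is independent of $\nu$. An isogeny $\phi:B\ra B'$ of $p$-power degree is \'etale on N\'eron models outside $S$. Changing variables, we find
\[
\frac{\Omega(B')}{\Omega(B)}=\prod_{v\mid S}\frac{|B'(E_v)/\phi B(E_v)|}{|B(E_v)[\phi]|}.
\]
The product in the lemma is therefore $\Omega((P/N)^{\eps_0})/\Omega(P^{\eps_0})$. By the finiteness of isogeny classes, we can choose $P$ to maximize $\Omega(P^{\eps_0})$.
\end{proof}

We fix such a $P$ for each $\chi$, and use it in place of $P_\chi$ in \eqref{eq:decomp}.

\section{The average size of the Selmer group}
\label{s:moment}

A {\em marked prime} is a prime $\qq$ of $K$ outside $S$, split completely over $F$, together with a generator $a$ of $\qq\OO_{K,S}$ and two elements $\tau,\varphi$ of a decomposition group at $\qq$. Here $\varphi$ is a Frobenius element, and $\tau$ is an element of inertia with $k_a(\tau)=1$. The {\em type} of the marked prime is the image of $a$ in the finite group $\prod_{v\mid S}K_v^\times/K_v^{\times p}$.

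For an $\Fp[\Delta]$-module $D$ and $m\in D$, the class $\cores_{K/F}(k_a\otimes m)$ restricts on $G_K$ to the homomorphism $\gamma\mapsto\Phi_a(\gamma)m$, where
\[
\Phi_a(\gamma)=\sum_{\delta\in\Delta}k_a(\delta^{-1}\gamma\delta)\,\delta\in\Fp[\Delta].
\]
Given marked primes $(\qq_i,a_i,\tau_i,\varphi_i)$ over distinct primes $q_i$ of $F$, put
\[
c_i(m)=\cores_{K/F}(k_{a_i}\otimes m),\qquad s_{ij}=\Phi_{a_j}(\varphi_i)=\sum_\delta s_{ij}(\delta)\delta .
\]
We use three standard facts.
\begin{itemize}
\item[(i)] The class $c_i(m)$ is unramified outside $S\cup\{q_i\}$ and takes the value $m$ at $\tau_i$. By the double coset formula, its restrictions at $S$ depend only on $m$ and the type of $\qq_i$.
\item[(ii)] The value at $\varphi_i$ of a homomorphism $G_K\ra\Fp$ unramified outside $S$ depends only on the type of $\qq_i$. If these values vanish for all types, the homomorphism is zero. This follows from Artin reciprocity, as $\OO_{K,S}$ is principal.
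\item[(iii)] For $i\neq j$, the coefficient $s_{ij}(\delta)$ is the $p$th power residue symbol of $a_j$ at $\delta^{-1}\qq_i$. Let $\omega:\Delta\ra\Fp^\times$ be the cyclotomic character. The reciprocity law for $a_i$ and $\delta a_j$ shows that $s_{ji}(\delta^{-1})-\omega(\delta)s_{ij}(\delta)$ depends only on $\delta$ and the two types.
\end{itemize}

We cannot prescribe the diagonal symbols $s_{ii}$, but we can hold them fixed.

\begin{lem}
Given types $t_1,\dots,t_k$, there are $e_1,\dots,e_k\in\Fp[\Delta]$ such that every choice of $(s_{ij})_{i<j}$ is realized by marked primes of these types with $s_{ii}=e_i$.
\label{le:realize}
\end{lem}

\begin{proof}
A {\em condition} on a marked prime requires it to avoid a finite set $\Sigma$ of primes of $F$ outside $S$, and prescribes the power residue symbols of $a$ at all primes above $\Sigma$. Every ray class contains infinitely many primes of degree one, so every condition is met by marked primes of every type.

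For each type $t$ there are a condition $C_t$ and an element $e(t)$ such that every condition extending $C_t$ is met by a marked prime of type $t$ with $\Phi_a(\varphi)=e(t)$. Otherwise, by extending the empty condition repeatedly, we could exclude each of the finitely many values of $\Phi_a(\varphi)$ in turn, and reach a condition met by no marked prime of type $t$.

Put $e_i=e(t_i)$, and choose the primes in order, avoiding the sets $\Sigma$ of all the $C_t$. At step $j$, prescribing $s_{ij}$ for $i<j$ amounts to extending $C_{t_j}$.
\end{proof}

Let $r$ be a large multiple of $p$. Let $(t_i,w_i)$ be a list in which each pair consisting of a type and an element of $W$ occurs $r$ times. Choose the $s_{ij}$, for $i<j$, independently and uniformly at random in $\Fp[\Delta]$, realize them by Lemma~\ref{le:realize}, and set
\[
\xi=\xi_0+\sum_ic_i(w_i).
\]
By (i), and because $p\mid r$, the classes $\xi$ and $\xi_0$ agree at every place of $S$.

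\begin{prop}
For each $\chi$, put $\eps=\chi\circ\xi$. As $r\ra\infty$, the expected order of the Selmer group $\Sel_\lambda(P^\eps/E)$ is at most $p^{(8h^2+13h)b_\chi}+o(1)$.
\label{pr:moment}
\end{prop}

The proposition implies Theorem~\ref{th:twist}. Indeed, $8h^2+13h<32g(Z)^2$. So for large $r$, concavity of the logarithm shows that the expected dimension of each Selmer group is at most $32g(Z)^2b_\chi$. Since $\rank P^\eps(E)\leq(p-1)\dim\Sel_\lambda(P^\eps/E)$, the sum in \eqref{eq:decomp} has expectation at most $32g(Z)^2b$.

\medskip

To prove the proposition, we first write down equations for the Selmer group. Put $M=P[\lambda]$ and
\[
\MM=\Ind_{G_E}^{G_F}M=\bigoplus_{\psi\in\Delta\chi}M_\psi ,
\]
and identify $H^1(E,M)$ with $H^1(F,\MM)$. Let $w\in W$ act on $M_\psi$ by the scalar $\psi(w)$, so that $\delta(wm)=(\delta w)(\delta m)$. For this and other induced modules, a subscript $w$ denotes the projection to the sum of the components with $\psi(w)\neq0$.

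At places $v$ above $S$ the local condition is $L_v(M)$. At other places where $\eps$ is unramified, it is the unramified condition. Suppose $\eps$ ramifies at a place $v$ above $q_i$. Then $P^\eps(E_v)[p^\infty]=M$, so $M$ surjects onto $P^\eps(E_v)/\lambda$. As $P[\lambda^2]$ is constant over $E_v$, the Kummer class of $m=\lambda\tilde m\in M$ is $\gamma\mapsto(\zeta^{\eps(\gamma)}-1)\tilde m=\eps(\gamma)m$. So the local condition at $v$ is $\eps\otimes M$.

The places of $E$ above $q_i$ correspond to the $\psi\in\Delta\chi$, and $\eps$ ramifies at those with $\psi(w_i)\neq0$. Hence $x\in H^1(F,\MM)$ satisfies the conditions above $q_i$ if and only if
\[
x(\tau_i)=w_im_i\quad\text{and}\quad w_i\bigl(x(\varphi_i)-\xi(\varphi_i)m_i\bigr)=0
\]
for some $m_i\in\MM_{w_i}$, which is then unique. By (i), Selmer classes thus correspond to certain pairs $(x_0,m)$, with $x_0\in H^1(G_S(F),\MM)$ and $m=(m_i)\in\prod_i\MM_{w_i}$, through the formula
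\[
x=x_0+\sum_ic_i(w_im_i).
\]
The conditions at $S$ on such a pair do not depend on the random choice. The remaining conditions are, for each $i$,
\begin{equation}
w_i\Bigl(x_0(\varphi_i)-\xi_0(\varphi_i)m_i+\sum_j\sum_\delta s_{ij}(\delta)\,(\delta w_j)(\delta m_j-m_i)\Bigr)=0 .
\label{eq:selmer}
\end{equation}
By (ii), (iii) and Lemma~\ref{le:realize}, for a fixed pair the left sides define an affine function of $(s_{ij})_{i<j}$, with values in $\prod_i\MM_{w_i}$. Call the pair {\em possible} if it satisfies the conditions at $S$ and this function has a zero. Let $n(m)$ be the number of $x_0$ for which $(x_0,m)$ is possible. It is bounded independently of $r$.

Put $\HH=\MM\oplus\MM^*$. For $u=(m,m')\in\HH$, let $Q_\psi(u)=\langle m_\psi,m'_\psi\rangle\in\Fp$. Given $u\in\HH_w$ and $u'\in\HH_{w'}$, we say that $(w,u)$ and $(w',u')$ are {\em unlinked} if
\begin{equation}
\sum_\psi\psi(w)\,\psi(\delta w')\,Q_\psi(u-\delta u')=0\qquad\text{for all }\delta\in\Delta .
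\label{eq:unlinked}
\end{equation}
This relation is symmetric, because $\delta$ multiplies the pairing by $\omega(\delta)$.

Pair the left side of \eqref{eq:selmer} with $m_i'\in\MM^*_{w_i}$ and sum over $i$. By (iii), the coefficient of $s_{ij}(\delta)$, for $i<j$, is
\begin{multline*}
\langle w_i(\delta w_j)(\delta m_j-m_i),m_i'\rangle+\omega(\delta)\langle w_j(\delta^{-1}w_i)(\delta^{-1}m_i-m_j),m_j'\rangle\\
=-\langle w_i(\delta w_j)(m_i-\delta m_j),\,m_i'-\delta m_j'\rangle .
\end{multline*}
So $(m'_i)$ annihilates the image of the linear part of our affine function exactly when the $(w_i,u_i)$, with $u_i=(m_i,m_i')$, are pairwise unlinked. A possible pair satisfies \eqref{eq:selmer} with probability equal to the reciprocal of the order of that image. The expected order of the Selmer group is therefore
\begin{equation}
\frac1{\prod_i|\MM_{w_i}|}\ \sum_{(u_i)\text{ pairwise unlinked}}n(m).
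\label{eq:expect}
\end{equation}

Call $(\UU_w)_{w\in W}$, with $\UU_w\subset\HH_w$, an {\em unlinked family} if \eqref{eq:unlinked} holds for all $w,w'$ and all $u\in\UU_w$, $u'\in\UU_{w'}$. Call it {\em full} if moreover $|\UU_w|=|\MM_w|$ for every $w$.

\begin{lem}
\label{le:unlinked}
\begin{enumerate}
\item For fixed $w$, a set of pairwise unlinked pairs $(w,u)$ has at most $|\MM_w|$ elements.
\item A full family has the form $\UU_w=(u_0+\Ind\Lambda)_w$, where $\Lambda\subset M\oplus M^*$ is a $G_E$-submodule and $u_0\in\HH$ is $\Delta$-invariant modulo $\Ind\Lambda$.
\item There are at most $p^{4h^2b_\chi+2h}$ full families.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\delta=1$ and $w'=w$ in \eqref{eq:unlinked}. The nondegenerate quadratic form $\sum\psi(w)^2Q_\psi$ on $\HH_w$ vanishes on all differences of elements of the set. These differences therefore span a subspace on which the form vanishes, and such a subspace has at most half the dimension of $\HH_w$. This proves (1). It also shows that, in a full family, $\UU_w=u_w+\Lambda_w$, where $\Lambda_w=\Lambda_w^\perp$ and the form vanishes on $\Lambda_w$.

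Fix $w,w',\delta$, and let $\beta$ be the bilinear form attached to $Q=\sum\psi(w)\psi(\delta w')Q_\psi$. Since $Q$ vanishes on the coset $u_w-\delta u_{w'}+\Lambda_w+\delta\Lambda_{w'}$, the form $\beta$ vanishes identically on $\Lambda_w+\delta\Lambda_{w'}$.

For $\delta=1$, this says that multiplication by the function $\psi\mapsto\psi(w')/\psi(w)$ sends $\Lambda_w$ into $\Lambda_w^\perp=\Lambda_w$. By (a), distinct elements of $\Delta\chi$ are not proportional, so as $w'$ varies these functions separate the $\psi$ with $\psi(w)\neq0$. Hence $\Lambda_w=\bigoplus\Lambda_{w,\psi}$, where $Q_\psi$ vanishes on $\Lambda_{w,\psi}$ and $\Lambda_{w,\psi}=\Lambda_{w,\psi}^\perp$.

Now $\beta(\Lambda_w,\delta\Lambda_{w'})=0$ gives $\Lambda_{w,\psi}=(\delta\Lambda_{w'})_\psi$ whenever $\psi(w)\psi(\delta w')\neq0$. So $\Lambda_{w,\psi}$ is a space $\Lambda_\psi$ independent of $w$, and $\bigoplus\Lambda_\psi$ is $\Delta$-stable. It equals $\Ind\Lambda$ for $\Lambda=\Lambda_\chi$. Finally, since $Q$ vanishes on $\Lambda_w$, we have $\beta(u_w-\delta u_{w'},\Lambda_w)=0$. So the $\psi$-components of $u_w$ and $\delta u_{w'}$ agree modulo $\Lambda_\psi$ whenever $\psi(w)\psi(\delta w')\neq0$. The $u_w$ therefore glue to an invariant element of $\HH/\Ind\Lambda$. This proves (2).

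For (3), the image of $\Fp[G_E]$ in $\End(M\oplus M^*)$ contains a semisimple subalgebra $R$ complementary to its radical, by the Wedderburn--Malcev theorem. Every submodule is the image of an $R$-endomorphism. So the number of $\Lambda$ is at most $|\End_{G_E}((M\oplus M^*)^{ss})|$, where $ss$ denotes semisimplification. Over $\bar\F_p$, such an endomorphism preserves the $A$-eigenspaces, which have dimension $2h$ by \eqref{eq:mult}. It is determined by its effect on one eigenspace from each $G_E$-orbit. This leaves at most $p^{4h^2b_\chi}$ choices of $\Lambda$. The class of $u_0$ lies in $((M\oplus M^*)/\Lambda)^{G_E}$, which has order at most $p^{2h}$, again by \eqref{eq:mult}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:moment}]
Given a sequence $(u_i)$ in \eqref{eq:expect}, let $\UU_w$ be the set of values taken at least twice among the indices with $w_i=w$. These sets form an unlinked family, and they are nonempty for large $r$. A given family arises from at most $r^{O(1)}\prod_i|\UU_{w_i}|$ sequences. Each $w$ occurs at least $r$ times, so the families which are not full contribute $o(1)$.

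Fix a full family. By Lemma~\ref{le:unlinked}(1), a sequence giving rise to it has $u_i\in\UU_{w_i}$ for all $i$. Let $N$ be the projection of $\Lambda$ to $M$, put $\NN=\Ind N$, and let $m_0$ be the projection of $u_0$ to $\MM$. The map $\UU_w\ra(m_0+\NN)_w$ has fibers of equal size. So the family contributes at most
\[
|\mathcal P|\Big/\prod_i|\NN_{w_i}|
\]
to \eqref{eq:expect}, where $\mathcal P$ is the set of possible pairs with $m_i\in(m_0+\NN)_{w_i}$ for all $i$.

For such pairs $w_i(\delta w_j)(\delta m_j-m_i)\in\NN$, because $m_0$ is invariant modulo $\NN$. So \eqref{eq:selmer} shows that the class of $w_ix_0(\varphi_i)$ modulo $\NN$ is the same for all members of $\mathcal P$. Fix one realization of the marked primes, so that pairs are identified with cohomology classes. Let $y\in H^1(E,M)$ be the difference of two members of $\mathcal P$. Its image $\bar y\in H^1(E,M/N)$ is unramified outside $S$, and vanishes at $\varphi_i$ whenever $\chi(w_i)\neq0$. Every type occurs among these $i$, so $\bar y$ is inflated from $\Gal(K/E)$ by (ii). Also $M/N\subset(P/N)[\lambda]$, and $\bar y$ vanishes in $H^1(E_v,(P/N)^{\eps_0})$ for $v$ above $S$. By Lemma~\ref{le:inflated} there are at most $p^{h(2h+5)}$ values of $\bar y$. Hence
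\[
|\mathcal P|\leq p^{h(2h+5)}\,|\Sel(N)|.
\]
Here $\Sel(N)\subset H^1(E,N)$ is defined by the conditions $L_v(N)$ above $S$, no condition at the other places where $\eps$ ramifies, and the unramified condition elsewhere.

Let $\Sel(N^*)$ be defined by the orthogonal conditions. The Greenberg--Wiles formula \cite[8.7.9]{NSW} gives
\[
\frac{|\Sel(N)|}{|\Sel(N^*)|}=\frac{|H^0(E,N)|}{|H^0(E,N^*)|}\cdot\prod_{v\mid S}\frac{|L_v(N)|}{|H^0(E_v,N)|}\cdot\prod_i|\NN_{w_i}|\ \leq\ p^h\prod_i|\NN_{w_i}| .
\]
In the equality, each place with no condition contributes a factor $|N|$. The inequality uses \eqref{eq:mult} and Lemma~\ref{le:isogeny}.

A class in $\Sel(N^*)$ is unramified outside $S$ and vanishes at $\varphi_i$ whenever $\chi(w_i)\neq0$. So it too is inflated from $\Gal(K/E)$. Let $P'\in\mathcal I_\chi$ be the dual of $P/N$, with the contragredient action of $\zeta$. Then $N^*\subset P'[\lambda]$ is the kernel of the dual isogeny. By Tate's local duality for abelian varieties, $L_v(N)^\perp$ is the kernel of $H^1(E_v,N^*)\ra H^1(E_v,P'^{\eps_0})$. Lemma~\ref{le:inflated} now gives $|\Sel(N^*)|\leq p^{h(2h+5)}$.

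Thus each full family contributes at most $p^{4h^2+11h}$. By Lemma~\ref{le:unlinked}(3), the total is at most $p^{4h^2b_\chi+4h^2+13h}\leq p^{(8h^2+13h)b_\chi}$.
\end{proof}

\section{Pro-$p$ towers}

When $A$ is trivial, Theorem~\ref{th:twist} gives a sublinear bound for the new part of the Jacobian if most Galois orbits on $W^\vee$ are much larger than $g(Z)$. The next lemma produces such orbits.

\begin{lem}
Let $X'\ra X$ be a cover of curves, not necessarily proper, which is a torsor under a finite $G_F$-module $\Theta$. Suppose $X'$ has Euler characteristic $-e<0$. Put $W=J(X')[p]$, and let $c$ be the codimension of $W^\vee$ in $H=H^1(X'_{\bar F},\Fp)$. Let $\Theta_1\subset\Theta$ be a subgroup, each element of which acts on $H$ as some element of $G_F$ does. Put $d=|\Theta_1|\cdot[F(\Theta):F]$. Then $G_F$ has at most
\[
|W|\bigl(d^{-1}+d^2p^{\,c-e/4}\bigr)
\]
orbits on $W^\vee$.
\label{le:orbits}
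\end{lem}

\begin{proof}
Let $\theta\in\Theta$ be nontrivial. The Hochschild--Serre sequence for $X'\ra X'/\langle\theta\rangle$ gives
\[
\dim H^\theta\leq\dim H^1(X'_{\bar F}/\langle\theta\rangle,\Fp)\leq\dim H-e/2 .
\]
So $\theta-1$ has rank at least $e/2$ on $H$. If $\sigma\in G_F$ acts nontrivially on $\Theta$, then some commutator $[\sigma,\theta]$ is a nontrivial element of $\Theta$. Hence $\sigma-1$ has rank at least $e/4$.

Multiply representatives for $\Gal(F(\Theta)/F)$ by elements of $G_F$ inducing the elements of $\Theta_1$. We obtain $\sigma_1,\dots,\sigma_d$ such that $\sigma_i-\sigma_j$ has rank at least $e/4$ on $H$ whenever $i\neq j$. So the $\sigma_i\chi$ are distinct for all but a proportion $d^2p^{c-e/4}$ of the $\chi\in W^\vee$.
\end{proof}

\begin{thm}
Let $X/F$ be a proper curve of genus $g\geq2$, and let $p$ be a prime. There are a finite extension $F'/F$, a pro-$p$ tower $(Y_n)$ over $X_{F'}$ satisfying the hypotheses of \eqref{eq:ell}, and forms $Y_n'$ of the covers $Y_n\ra X_{F'}$, such that
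\[
\rank J(Y_n')(F')=O\bigl(p^{-n}g(Y'_n)\bigr).
\]
\label{th:prop}
\end{thm}

\begin{proof}
Put $J=J(X)$. Enlarge $F$ so that $J[p]$, all endomorphisms of $J$, and a point $x_0\in X$ are defined over $F$. For a point $x$ of $X$, let $X_n^x$ be the pullback of $[p^n]:J\ra J$ under the Abel--Jacobi map based at $x$. Let $K_\infty$ be the field generated by $J[p^\infty]$ and all the $J(X_n^{x_0})[p]$. Under the hypotheses of \eqref{eq:ell}, Galois acts unipotently on the $p$-torsion of each Jacobian in a tower \cite[Lemma 2.2]{El}. So $K_\infty/F$ is a pro-$p$ extension.

We first choose a sufficiently general base point. Take a simply branched map $X\ra\P^1$ over $F$ of degree $m\geq5$. Its monodromy group is $S_m$. Let $x_1,\dots,x_m$ be the points of its generic fiber. Suppose $\alpha\in\End J$ kills $x_1-x_2$. Then it kills every $x_i-x_j$, so $m\alpha(x_1-x_0)=\alpha(\sum x_i-mx_0)$ is constant, and $\alpha=0$. By Hilbert's irreducibility theorem and N\'eron's specialization theorem \cite[\S\S9, 11.1]{Se}, some fiber over $\P^1(F)$ has a splitting field $F'$ with group $S_m$, and contains points $x,x'$ for which $\alpha\mapsto\alpha(x-x')$ is injective on $\End J$. Since $K_\infty/F$ is pro-$p$, the image of $G_{K_\infty}$ in $S_m$ contains the alternating group. So there is a $\sigma\in G_{K_\infty}$ with $\sigma x=x'$.

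Let $\kappa:G_{F'}\ra T_pJ$ be a Kummer cocycle for $x-x_0$. We claim that $\kappa(G_{K_\infty F'})$ is open; the argument is in the style of Ribet \cite{Ri}. If it is not open, it spans a proper subrepresentation of $V_pJ$. By Faltings' semisimplicity and isogeny theorems \cite{Fa}, it is then killed by a nonzero $\alpha\in\End J\otimes\Q_p$. So $\alpha\kappa$ is inflated from $\Gal(K_\infty F'/F')$. The element $\sigma$ centralizes this group and acts trivially on $V_pJ$, so it fixes the class of $\alpha\kappa$. Thus $\alpha(x-x')=0$ in $J(F')\otimes\Q_p$, a contradiction.

Now work over $F'$. Put $X_n=X_n^x$ and $W=J(X_n)[p]$. The curves $X_n$ have compatible rational points. Let $Y_n\ra X_n$ be the pullback of $[p]$ under the corresponding Abel--Jacobi map. The $Y_n$ form a pro-$p$ tower over $X$, with good reduction away from $p\infty$ and the bad primes of $X$.

The cover $X_n$ is the twist of $X_n^{x_0}$ by $\pm\kappa$. So Lemma~\ref{le:orbits} applies with $\Theta=J[p^n]$ and with $\Theta_1$ of bounded index. Here $c=0$ and $e=(2g-2)p^{2gn}$. Since $F'(\Theta)$ contains $\mu_{p^n}$, we have $p^{(2g+1)n}\ll d\leq p^{O(n)}$. So there are $O(|W|p^{-(2g+1)n})$ orbits on $W^\vee$.

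Galois acts unipotently on $W$, so Theorem~\ref{th:twist} applies with $Z=U=X_n$. Together with \eqref{eq:ell} for the tower $(X_n)$, it yields a twist $Y_n'$ of $Y_n$ with
\[
\rank J(Y_n')(F')\ll g(X_n)+g(X_n)^2\,|W|\,p^{-(2g+1)n}\ll p^{-n}g(Y'_n).\qedhere
\]
\end{proof}

\begin{exmp}
\label{ex:fermat}
Let $X=\P^1-\{0,1,\infty\}$, and let $F$ be any number field containing $\mu_p$. Choose distinct primes $q_1,q_2\neq p$ which are unramified in $F$, and an integer $a$ such that $q_1$ divides $a$ exactly once and $q_2$ divides $1-a$ exactly once. Let $X_n$ be the twisted Fermat curve
\[
ax^{p^n}+(1-a)y^{p^n}=z^{p^n},\qquad xyz\neq0 ,
\]
and construct $Y_n$ as above from the point $(1:1:1)$. Inertia at $q_1$ and $q_2$ acts on $H^1(X_{n,\bar F},\Fp)$ through the two factors of $\Theta=\mu_{p^n}^2$. So Lemma~\ref{le:orbits} applies with $\Theta_1=\Theta$, $d\asymp p^{3n}$, $e=p^{2n}$ and $c=3p^n-1$. Applying Theorem~\ref{th:twist} to the compactification of $X_n$, we again get forms $Y_n'$ of rank $O(p^{-n}g(Y_n'))$, this time with no extension of $F$.
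\end{exmp}

\section{Covers over the given field}

To work over $F$ itself, and to save a power of the genus, we get our large orbits from $A^\vee$ rather than from $W^\vee$.

\begin{thm}
Let $X/F$ be a proper curve of genus $g\geq2$. There are a constant $C$ and covers $Y'\ra X$ over $F$, of arbitrarily large genus, such that
\[
\rank J(Y')(F)\leq C\,g(Y')^{2g/(2g+1)}(\log g(Y'))^2 .
\]
\label{th:main}
\end{thm}

\begin{proof}
Put $J=J(X)$ and fix an odd prime $\ell\nmid2g-2$. Implied constants depend only on $X$, $F$ and $\ell$. Let $X_k$ be the pullback of $[\ell^k]:J\ra J$ under the map $x\mapsto(2g-2)x-K_X$, where $K_X$ is a canonical divisor. This map is multiplication by $2g-2$ on homology, so $X_k$ is geometrically connected. Let $T_0$ consist of the places above $2\ell\infty$ and the bad primes of $X$. We apply Theorem~\ref{th:twist} with $p=2$ and $Z=X_m$, for $m$ large.

{\em The torsor $Y$.} Let $f:Z\ra X$ be the projection, and put $B=J(Z)/f^*J$ and $W=B[2]$. Map $Z$ to $B$ by sending $z$ to the image of the divisor $(\deg f)z-f^*f(z)$. On homology this map is $\deg f$ times the projection $J(Z)\ra B$. The projection has connected kernel and $\deg f$ is odd, so $H_1(Z_{\bar F},\F_2)$ surjects onto $W$. Pulling back $[2]:B\ra B$ therefore gives a geometrically connected $W$-torsor $Y\ra Z$. We have $|W|=4^{g(Z)-g}$.

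{\em The torsor $U$.} Choose $n$ with $|W|\leq\ell^n<\ell|W|$, and put $A=J[\ell^n]$. Then $U_0=X_{m+n}$ is an $A$-torsor over $Z$. Let $\theta_1,\dots,\theta_{2g}$ be a basis of $A$, and put $L=F(A)$, which contains $\mu_{\ell^n}$. Choose distinct primes $q_1,\dots,q_{2g}\notin T_0$ of $F$ which split completely in the Hilbert class field of $L$, and at which $J(Y\times_ZU_0)$ has good reduction. Let $a_i$ generate a prime of $L$ above $q_i$, and let $k_i:G_L\ra\Z/\ell^n\Z$ be its Kummer character. Put
\[
\eta=\sum_i\cores_{L/F}(k_i\otimes\theta_i)\in H^1(F,A),\qquad U=U_0^\eta .
\]
Inertia at $(a_i)$ acts trivially on $V_2J(Y\times_ZU_0)$, and $\eta$ maps it onto $\langle\theta_i\rangle$. So it acts on $V_2J(Y\times_ZU)$ through the full group $\langle\theta_i\rangle$. This verifies hypothesis (b), and (a) holds because $p=2$.

{\em The rank of $J(U)$.} The cover $U\ra X$ is geometrically Galois of $\ell$-power degree, with good reduction away from $T=T_0\cup\{q_1,\dots,q_{2g}\}$. Regard it as a layer of an eventually constant pro-$\ell$ tower, and apply \eqref{eq:ell} over $F_1=F(J[\ell])$. Since
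\[
\dim H^1(G_T(F_1),\F_\ell)\leq\dim H^1(G_{T_0}(F_1),\F_\ell)+2g[F_1:F],
\]
we obtain $\rank J(U)(F)\ll g(U)\ll g(Z)\ell^{2gn}$.

{\em The number of orbits.} By a theorem of Bogomolov \cite{Bo}, the image of $G_F$ in $\Aut(T_\ell J)$ contains an open subgroup of the scalars $\Z_\ell^\times$. So a character of $A$ of order $\ell^j$ has an orbit of size $\gg\ell^j$, and $A^\vee$ has $O(\ell^{(2g-1)n})$ orbits. Hence $b\ll|W|\ell^{(2g-1)n}\leq\ell^{2gn}$.

Theorem~\ref{th:twist} now provides a cover $Y'=Y^\xi\times_ZU$ of $X$ with
\[
\rank J(Y')(F)\ll g(Z)^2\,\ell^{2gn}.
\]
On the other hand,
\[
g(Y')-1=(g(Z)-1)\,|W|\,\ell^{2gn}\geq\ell^{(2g+1)n-1},
\]
and $g(Z)\ll\log|W|\leq\log g(Y')$. The theorem follows on letting $m\ra\infty$.
\end{proof}

Theorem~\ref{th:main} applies equally to every cover of $X$. Using it repeatedly, we obtain an infinite tower of covers of $X$ over $F$ along which the ratio of the rank to the genus tends to $0$.

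\end{document}
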